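\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\setlist[enumerate]{label=(\roman*),leftmargin=2.6em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hA}{\widehat A}

\title[Complete Metrizable Division Algebras]{A Complete Metrizable Complex Division Algebra Need Not Be One-Dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1960, \.Zelazko extended the Gelfand--Mazur theorem to complete metrizable algebras that are locally convex or locally bounded. Whether completeness and metrizability alone suffice is a classical problem of topological algebra. We show that they do not. In fact, every countably generated complex division algebra, commutative or not, is dense in a separable complete metrizable division algebra with continuous inversion.

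The proof rests on a general completion theorem. Han recently showed that the completion of a continuous inverse algebra (CIA) need not be a CIA. We prove that every $\sigma$-compact metrizable CIA is nevertheless dense and inverse-closed in a complete metrizable CIA lying inside its completion. A second construction, based on stationary conformal martingales, embeds every field extension of $\C$ in an algebraically closed complete metrizable field. Such a field is never separable unless it is $\C$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Continuous inverse algebras and completeness}

In this paper, a topological algebra is a Hausdorff complex topological vector space with a jointly continuous associative multiplication and an identity $1\ne0$. An \emph{$F$-algebra} is a complete metrizable topological algebra. A \emph{continuous inverse algebra}, or CIA, is a topological algebra $A$ whose unit group $A^\times$ is open and whose inversion is continuous. We do not include local convexity in this definition, although it is customary to do so in Lie theory.

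Neeb asked whether the completion of a locally convex CIA is a CIA \cite[Problem~VIII.1]{Neeb}. The answer is yes for commutative algebras \cite[Proposition~10.6.10]{GN}, and Han \cite{Han} has shown that it is no in general: completion can create nonunits arbitrarily close to $1$.

Two questions lie behind this result. If the usual completion fails, is there another complete metrizable algebra that contains the given CIA and preserves its spectra? And does completeness force those spectra to be nonempty? The first question turns out to have a positive answer for all $\sigma$-compact metrizable CIAs. This leads to a negative answer to the second.

\subsection{A problem from 1960}

Nonemptiness of spectra is the content of the Gelfand--Mazur theorem, by which $\C$ is the only complex Banach division algebra. Arens \cite{Arens} proved the same for locally convex division algebras with continuous inversion. \.Zelazko proved it for locally convex $F$-algebras \cite{ZelB0} and for locally bounded $F$-algebras \cite{ZelLB}; see also \cite{ZelMG}. His work left the following problem.
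\begin{quote}
Is every complex $F$-algebra that is a division algebra equal to $\C$?
\end{quote}
We know of no earlier solution.

Neither completeness nor metrizability suffices alone. Williamson \cite{Williamson} made the field $\C(z)$ into an incomplete metrizable CIA by means of convergence in measure, and Waelbroeck \cite{Waelbroeck} gave it a complete nonmetrizable topology. Completing Williamson's field does not help. By Runge's theorem, the result is the algebra of all measurable functions, where indicator functions of sets of nearly full measure are nonunits close to $1$. Thus the obvious approach runs into the same loss of openness as in \cite{Han}.

\subsection{Main theorems and their strength}

A complex division algebra is \emph{countably generated} if it is generated, as a division ring, by $\C$ and a countable set.

\begin{theorem}[Complete division algebras]\label{thm:main}
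Every countably generated complex division algebra is a dense subalgebra of a separable $F$-algebra that is a division algebra with continuous inversion.
\end{theorem}

Already $\C(z)$ settles the problem. The theorem also applies to the Weyl skew field and to the free skew fields on countably many generators. Hence the failure of the Gelfand--Mazur theorem is total: a separable complete metrizable division algebra need not be commutative, or even finite-dimensional over its centre.

The main tool is the following counterpart to Han's example. We write $\hA$ for the completion of $A$.

\begin{theorem}[Rapid completion]\label{thm:rapid}
Let $A$ be a $\sigma$-compact metrizable CIA. There is a subalgebra $E$ with $A\subseteq E\subseteq\hA$ and a topology on $E$, finer than that induced by $\hA$, such that:
\begin{enumerate}
\item $E$ is a separable $F$-algebra and a CIA, and $A$ is dense in $E$;
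\item $E^\times=E\setminus\overline{A\setminus A^\times}$, the closure being taken in $\hA$.
\end{enumerate}
In particular, $A\cap E^\times=A^\times$, and $E$ is a division algebra whenever $A$ is. If $A$ is locally convex and of countable dimension, then $E$ can be chosen locally convex.
\end{theorem}

For fields, a different method removes all countability assumptions.

\begin{theorem}[Arbitrary fields]\label{thm:fields}
Every field extension $L$ of $\C$ is a subalgebra of an $F$-algebra that is an algebraically closed field with continuous inversion. The closure of $L$ in it is again a field.
\end{theorem}

Separability and algebraic closure cannot be achieved together.

\begin{theorem}[The separable obstruction]\label{thm:roots}
Let $K\ne\C$ be a separable $F$-algebra that is a field. For every $n\ge2$, the subgroup of $n$th powers has uncountable index in $K^\times$. Hence $\C$ is the only separable $F$-algebra that is an algebraically closed field.
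\end{theorem}

\subsection{Constructions and proof mechanisms}

To prove Theorem~\ref{thm:rapid}, we exhaust $A$ by compact sets $C_d$ such that one algebraic operation raises the index $d$ by at most one. We keep only those elements of $\hA$ whose distance to $C_d$ decays extremely fast. The inverses of their approximants may be unbounded, but they lie in compact sets known in advance, and the prescribed rate of decay overcomes them. Countably many rates suffice, which makes the resulting algebra metrizable. Defining a space by rates of approximation is a classical idea \cite{Pietsch}. The closest model for our use of it is Gonchar's class of functions admitting rapid rational approximation \cite{Gonchar}.

To prove Theorem~\ref{thm:fields}, we evaluate functions along a stationary Brownian path and require locally uniform convergence in probability. Every limit is a conformal local martingale in the sense of \cite{GS}. Such a process does not reach zero from a nonzero starting point, and ergodicity turns this fact into invertibility. Algebras of holomorphic martingales appear in the work of Varopoulos \cite{Varopoulos}, and the resulting uniqueness principle is a relative of Fuglede's identity theorem for finely holomorphic functions \cite{Fuglede}.

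Section~2 topologizes countably generated division algebras. Section~3 constructs the rapid completion and proves Theorems~\ref{thm:main} and~\ref{thm:rapid}. Sections~4 and~5, which are independent of these, prove Theorem~\ref{thm:fields}. Section~6 proves Theorem~\ref{thm:roots}, and Section~7 collects consequences.

\section{The division-algebra input}

Theorem~\ref{thm:rapid} needs a topology to start from. In this section we construct one on an arbitrary complex division algebra $D$ generated by $\C$ and elements $g_1,g_2,\ldots$.

\subsection{Rational expressions with scalar parameters}

An \emph{expression in $m$ variables} is a formal term built from the $g_j$ and variables $\lambda_1,\ldots,\lambda_m$ by addition, subtraction, multiplication and inversion. The domain $O_e\subseteq\C^m$ of an expression $e$ consists of those $\lambda$ at which evaluation never requires the inverse of $0$. Thus $e$ defines a map $O_e\to D$. There are countably many expressions, and every element of $D$ is a value of one of them.

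Let $R:=D[\lambda_1,\ldots,\lambda_m]$ be the polynomial ring in central variables. Evaluation at $\mu\in\C^m$ is a homomorphism $R\to D$, so
\[
\Sigma_\mu:=\{p\in R:p(\mu)\ne0\}
\]
is multiplicatively closed. We recall the standard proof that it is an Ore set.

\begin{lemma}[Local denominators]\label{lem:ore}
For $p\in\Sigma_\mu$ and $q\in R$, there are $s\in\Sigma_\mu$ and $t\in R$ with $sq=tp$.
\end{lemma}

\begin{proof}
The ring $R$ is Noetherian, and the kernel $\fm$ of evaluation at $\mu$ is generated by the central elements $\lambda_j-\mu_j$. The Artin--Rees lemma therefore applies \cite[Chapter~13]{GW}: if $N$ is a submodule of a finitely generated left module $M$, then $\fm^kM\cap N\subseteq\fm N$ for some $k$.

Take $M:=R/Rp$ and $N:=R\bar q$, where $\bar q$ is the class of $q$. Since $p(\mu)^{-1}p\in1+\fm$, we have $\fm M=M$. Hence $N=\fm N=\fm\bar q$, so $\bar q=u\bar q$ for some $u\in\fm$. Then $s:=1-u$ lies in $\Sigma_\mu$, and $sq\in Rp$.
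\end{proof}

\begin{lemma}[Nonvanishing is open]\label{lem:open}
For every expression $e$, the sets $O_e$ and $\{\lambda\in O_e:e(\lambda)\ne0\}$ are open in $\C^m$.
\end{lemma}

\begin{proof}
We first show that, for each $\mu\in O_e$, there are $p\in\Sigma_\mu$ and $q\in R$ with
\begin{equation}\label{eq:fraction}
p(\lambda)e(\lambda)=q(\lambda)\qquad(\lambda\in O_e).
\end{equation}
For generators and variables, take $p=1$. Suppose that $p_ie_i=q_i$ with $p_i\in\Sigma_\mu$ for $i=1,2$. Lemma~\ref{lem:ore} gives $s,s'\in\Sigma_\mu$ and $t,t'\in R$ with $sp_1=tp_2$ and $s'q_1=t'p_2$. Then
\[
sp_1(e_1\pm e_2)=sq_1\pm tq_2,
\qquad
s'p_1e_1e_2=t'q_2.
\]
If $e_1(\mu)\ne0$, then $q_1\in\Sigma_\mu$ and $q_1e_1^{-1}=p_1$. This proves \eqref{eq:fraction} by induction.

Now assume that $O_e$ is open and $e(\mu)\ne0$. Then $q(\mu)\ne0$ in \eqref{eq:fraction}. Since $q$ is a polynomial map into a finite-dimensional complex subspace of $D$, it is nonzero near $\mu$, and hence so is $e$. The domain of a sum, difference or product is the intersection of two domains, and the domain of $e^{-1}$ is the nonvanishing set of $e$. A second induction completes the proof.
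\end{proof}

\subsection{A $\sigma$-compact topology}

We first form a direct limit of compact sets and then weaken its topology. Direct limit topologies on algebras have been used for related purposes in \cite{Waelbroeck} and \cite{HanSaluta}.

\begin{proposition}[Initial topology]\label{prop:initial}
The algebra $D$ admits a topology that makes it a $\sigma$-compact metrizable CIA.
\end{proposition}

\begin{proof}
Let $T$ be the disjoint union of the domains of all expressions, and let $\pi:T\to D$ be the evaluation map. It is surjective. Since $T$ is locally compact and $\sigma$-compact, we may write $T=\bigcup_nQ_n$ with $Q_n$ compact and contained in the interior of $Q_{n+1}$.

Apply Lemma~\ref{lem:open} to differences of expressions in disjoint sets of variables. It shows that the relation $\pi(s)=\pi(t)$ is closed in $T\times T$. Hence $K_n:=\pi(Q_n)$ is compact and Hausdorff in the quotient topology, and $K_n\to K_{n+1}$ is an embedding. Give $D$ the direct limit topology of the $K_n$. This topology is Hausdorff, and $D\times D$ is the direct limit of the spaces $K_n\times K_n$; see \cite{FT}. The map $\pi$ is continuous.

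Subtraction and multiplication lift to continuous maps $T\times T\to T$, obtained by combining two expressions in disjoint sets of variables. Since $Q_n\times Q_n\to K_n\times K_n$ is a quotient map, both operations are continuous on $D\times D$. Similarly, inversion lifts to a continuous map $T\setminus\pi^{-1}(0)\to T$. The map $Q_n\setminus\pi^{-1}(0)\to K_n\setminus\{0\}$ is a quotient map, and the open set $D\setminus\{0\}$ is the direct limit of the sets $K_n\setminus\{0\}$. Thus inversion is continuous. The expression $\lambda_1$ shows that $\C\to D$ is continuous. Therefore $D$ is a CIA.

Choose balanced neighbourhoods $W_0\supseteq W_1\supseteq\cdots$ of $0$ such that $1\notin W_0$ and
\begin{gather*}
(W_{n+1}+W_{n+1})\cup W_{n+1}W_{n+1}\cup K_nW_{n+1}\cup W_{n+1}K_n\subseteq W_n,\\
(1+W_{n+1})^{-1}\subseteq1+W_n.
\end{gather*}
They form a base at $0$ for a weaker vector topology with jointly continuous multiplication. Their intersection is a proper ideal, hence zero, so this topology is Hausdorff and metrizable. Inversion is continuous at $1$, and therefore at every $a\ne0$, because $(a+w)^{-1}=(1+a^{-1}w)^{-1}a^{-1}$. The sets $K_n$ remain compact.
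\end{proof}

\section{The rapid completion}

Throughout this section, $A$ is a $\sigma$-compact metrizable CIA. Its completion $\hA$ is an $F$-algebra. Fix an $F$-norm $\|\cdot\|$ defining the topology of $\hA$, and put
\[
\delta(x):=\inf\{\|x-a\|:a\in A\setminus A^\times\}\qquad(x\in\hA).
\]
The function $\delta$ is $1$-Lipschitz. For $a\in A$, we have $\delta(a)>0$ exactly when $a\in A^\times$.

\subsection{Scales of complexity and precision}

Choose balanced compact sets $\{0\}=C_0\subseteq C_1\subseteq\cdots$ with union $A$ such that, for $d\ge1$,
\begin{gather}
(C_d+C_d)\cup C_dC_d\subseteq C_{d+1},\label{eq:C1}\\
a\in C_d,\ \delta(a)\ge1/d\quad\Longrightarrow\quad a^{-1}\in C_{d+1}.\label{eq:C2}
\end{gather}
This can be done recursively, since $\{a\in C_d:\delta(a)\ge1/d\}$ is a compact subset of $A^\times$.

Next choose closed balanced neighbourhoods $V_m\subseteq\{x:\|x\|\le2^{-m}\}$ of $0$ in $\hA$ such that, for $m\ge1$,
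\begin{equation}\label{eq:V}
(V_m+V_m+V_m)\cup V_mV_m\cup C_mV_m\cup V_mC_m\subseteq V_{m-1}.
\end{equation}
Induction on $k$ gives
\begin{equation}\label{eq:tail}
V_m+V_{m+1}+\cdots+V_{m+k}\subseteq V_{m-1}.
\end{equation}

\subsection{Rapid sets}

Call a set $S\subseteq\hA$ \emph{rapid} if, for every $n\ge0$,
\[
S\subseteq C_d+V_{n+d}\qquad\text{for all sufficiently large }d.
\]
Each $C_d$ is rapid, finite unions of rapid sets are rapid, and rapid sets are totally bounded.

\begin{lemma}[Sums and products]\label{lem:products}
If $S$ and $S'$ are rapid, then so are $S+S'$ and $SS'$.
\end{lemma}

\begin{proof}
Fix $n$, take $d$ large, and put $m:=n+d+2$. Elements $x\in S$ and $y\in S'$ can be written as $x=a+u$ and $y=b+v$ with $a,b\in C_{d-1}$ and $u,v\in V_m$. By \eqref{eq:C1} and \eqref{eq:V}, both
\[
x+y=(a+b)+(u+v)
\qquad\text{and}\qquad
xy=ab+(av+ub+uv)
\]
belong to $C_d+V_{m-2}=C_d+V_{n+d}$.
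\end{proof}

The next lemma is the reason for restricting to rapid sets.

\begin{lemma}[Inverses]\label{lem:inverses}
Let $S$ be rapid, with $\delta\ge\eta>0$ on $S$. Then $S\subseteq\hA^\times$, and $S^{-1}$ is rapid.
\end{lemma}

\begin{proof}
Fix $n\ge5$. Choose $d_0\ge1$ such that
\[
S\subseteq C_d+V_{n+d},\qquad 2^{-d}+1/d\le\eta\qquad(d\ge d_0).
\]
Let $x\in S$. For $d\ge d_0$, pick $a_d\in C_d$ with $x-a_d\in V_{n+d}$. Then $\delta(a_d)\ge1/d$, so $b_d:=a_d^{-1}$ lies in $C_{d+1}$ by \eqref{eq:C2}. Using \eqref{eq:V}, we obtain
\[
b_{d+1}-b_d=b_{d+1}(a_d-a_{d+1})b_d
\in C_{d+2}V_{n+d-1}C_{d+1}\subseteq V_{n+d-3}.
\]
By \eqref{eq:tail}, the sequence $(b_d)$ converges to some $y\in\hA$ with $y-b_d\in V_{n+d-4}$. Since $a_d\to x$, we have $xy=yx=1$. Moreover,
\[
x^{-1}\in C_{d+1}+V_{(n-5)+(d+1)}\qquad(d\ge d_0).
\]
The threshold $d_0$ does not depend on $x$, and $n\ge5$ was arbitrary.
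\end{proof}

\subsection{The complete algebra}

Define
\[
E:=\{x\in\hA:\{x\}\text{ is rapid}\},
\qquad
U_n:=\bigcap_{d\ge0}(C_d+V_{n+d}).
\]
By Lemma~\ref{lem:products}, $E$ is a subalgebra containing $A$. The sets $U_n$ decrease, are balanced and closed in $\hA$, and satisfy $U_n\subseteq V_n$.

\begin{lemma}[The topology of $E$]\label{lem:convergence}
The sets $U_n\cap E$ form a base at $0$ for a metrizable vector topology on $E$. For $x_k,x\in E$, we have $x_k\to x$ in this topology if and only if $x_k\to x$ in $\hA$ and the set $\{x_k:k\ge1\}$ is rapid.
\end{lemma}

\begin{proof}
For $d\ge1$, the inclusion $U_{n+2}\subseteq C_{d-1}+V_{n+d+1}$ gives $U_{n+2}+U_{n+2}\subseteq C_d+V_{n+d}$. The same holds for $d=0$. Hence
\[
U_{n+2}+U_{n+2}\subseteq U_n.
\]
Suppose that $S$ is rapid and that $S\subseteq C_d+V_{n+d}$ for $d\ge d_0$. Then
\begin{equation}\label{eq:small}
S\cap V_{n+d_0}\subseteq U_n,
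\end{equation}
because $V_{n+d_0}\subseteq V_{n+d}$ for $d<d_0$. For $x\in E$, apply this to the rapid set $\{\lambda x:|\lambda|\le1\}$. It shows that $U_n$ absorbs $x$. Together with $\bigcap_nU_n=\{0\}$, these facts prove the first assertion.

For the second, Lemma~\ref{lem:products} allows us to assume $x=0$. A rapid sequence tending to $0$ in $\hA$ eventually lies in each $U_n$, by \eqref{eq:small}. Conversely, suppose that $x_k\to0$ in $E$. Then $x_k\to0$ in $\hA$. For each $n$, all but finitely many $x_k$ lie in $U_n$, and the remaining ones form a rapid set. Hence all $x_k$ lie in $C_d+V_{n+d}$ once $d$ is large.
\end{proof}

\begin{proposition}[Completeness and density]\label{prop:E}
The algebra $E$ is a separable $F$-algebra, and $A$ is dense in $E$.
\end{proposition}

\begin{proof}
Multiplication is jointly continuous by Lemmas~\ref{lem:products} and~\ref{lem:convergence}.

Let $(x_k)$ be Cauchy in $E$, and let $x$ be its limit in $\hA$. Since $U_n$ is closed in $\hA$, for every $n$ we have $x-x_k\in U_n$ for all large $k$. Fixing one such $k$ and using $x_k\in E$, we obtain
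\[
x\in(C_d+V_{n+d})+(C_d+V_{n+d})\subseteq C_{d+1}+V_{n+d-1}
\]
for all large $d$. As $n$ is arbitrary, $x\in E$. It follows that $x_k\to x$ in $E$.

For density, let $x\in E$. For all large $k$, choose $a_k\in C_k$ with $x-a_k\in V_{n(k)+k}$, where $n(k)\to\infty$. Then $a_k\to x$ in $\hA$. Fix $n$, and let $d$ be so large that $n(k)\ge n+1$ for all $k\ge d$. If $k\le d$, then $a_k\in C_d$. If $k>d$, then
\[
a_k=a_d+(x-a_d)-(x-a_k)\in C_d+V_{n+d}.
\]
Thus $\{a_k\}$ is rapid, and $a_k\to x$ in $E$.

By Lemma~\ref{lem:convergence}, $E$ and $\hA$ induce the same topology on each $C_d$. Hence $E$ has a dense $\sigma$-compact subset and is separable.
\end{proof}

\subsection{The unit group}

\begin{proposition}[Units of the rapid completion]\label{prop:units}
We have $E^\times=\{x\in E:\delta(x)>0\}$. This set is open in $E$, and inversion is continuous on it.
\end{proposition}

\begin{proof}
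If $x\in E$ and $\delta(x)>0$, then $x\in E^\times$ by Lemma~\ref{lem:inverses}. Conversely, let $x\in E^\times$. Since $\delta(1)>0$, we can choose $b\in A$ so close to $x^{-1}$ that $\delta(bx)>0$ and $\delta(xb)>0$. For every $a\in A$ sufficiently close to $x$ in $\hA$, both $ba$ and $ab$ are then units of $A$, and hence so is $a$. Thus $\delta(x)>0$. Openness follows from continuity of $\delta$.

Let $x_k\to x$ in $E$, with all these elements in $E^\times$. Then $\{x_k\}$ is rapid and $\inf_k\delta(x_k)>0$. By Lemma~\ref{lem:inverses}, $\{x_k^{-1}\}$ is rapid, hence bounded in $\hA$. Therefore
\[
x_k^{-1}-x^{-1}=x_k^{-1}(x-x_k)x^{-1}\longrightarrow0
\]
in $\hA$. Lemma~\ref{lem:convergence} gives $x_k^{-1}\to x^{-1}$ in $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rapid}]
Propositions~\ref{prop:E} and~\ref{prop:units} give (i) and (ii). If $A$ is a division algebra, then $\delta(x)=\|x\|$, so every nonzero element of $E$ is a unit.

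Suppose that $A$ is locally convex and is the union of an increasing sequence of finite-dimensional subspaces $A_j$. Let $O$ be a connected component of $A_i\cap A^\times$. By Baire's theorem, inversion maps some nonempty open subset of $O$ into a single $A_j$. For every continuous linear functional $\varphi$ vanishing on $A_j$, the holomorphic function $a\mapsto\varphi(a^{-1})$ then vanishes on all of $O$. Hence $O^{-1}\subseteq A_j$.

A compact subset of $A_i\cap A^\times$ meets only finitely many components, so its inverses span a finite-dimensional space. We may therefore choose every $C_d$ convex and contained in a finite-dimensional subspace. If the $V_m$ are also chosen convex, then every $U_n$ is convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Topologize the division algebra by Proposition~\ref{prop:initial}, and apply Theorem~\ref{thm:rapid}.
\end{proof}

\section{Fields of stationary martingales}

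Rapid completion depends on $\sigma$-compactness, which is lost after one application. To reach arbitrary and algebraically closed fields, we need a class of topologies that is stable under both completion and algebraic extension.

\subsection{Martingale laws}

Let $\cC:=C(\R,\C)$, with the topology of locally uniform convergence. A \emph{process} is a random element of $\cC$, and processes that agree almost surely are identified. The processes on a probability space form an $F$-algebra under
\begin{equation}\label{eq:ucp}
\|X\|:=\sum_{n\ge1}2^{-n}\,\mathbb E\min\Bigl\{1,\sup_{|t|\le n}|X_t|\Bigr\}.
\end{equation}
This $F$-norm describes convergence in probability in $\cC$. Passing to almost surely convergent subsequences shows that $X\mapsto1/X$ is continuous on the set of \emph{zero-free} processes, meaning those whose paths almost surely never vanish.

Filtrations $(\cF_t)_{t\ge0}$ are tacitly augmented. We call a process $X$ a \emph{local martingale} if $X_s$ is $\cF_t$-measurable whenever $s\le t$, and $(X_t-X_0)_{t\ge0}$ is a local martingale in the usual sense. No integrability of $X_0$ is required. We use the following standard facts \cite[Chapters~IV and~V]{RY}.

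\begin{enumerate}[label=(M\arabic*),leftmargin=3.2em]
\item An adapted process $X$ is a local martingale exactly when, for each $n$, the process $X-X_0$ stopped on reaching modulus $n$ is a martingale. Hence the property passes to any smaller filtration to which $X$ is adapted. For the filtration generated by a family of processes, it can be tested on finite subfamilies containing $X$.
\item A limit in \eqref{eq:ucp} of local martingales $X^k$ is a local martingale. Indeed, pass to an almost surely convergent subsequence, stop when $\sup_k|X^k_t-X^k_0|$ reaches $n$, and use bounded convergence.
\item Suppose that $X^1,\ldots,X^m$ and all products $X^iX^j$ are local martingales. Then their complex bilinear brackets vanish. By It\^o's formula, $h(X^1,\ldots,X^m)$ is a local martingale as long as the path stays in an open set on which $h$ is holomorphic. Likewise, $\log|X^1|$ is a local martingale as long as $X^1\ne0$.
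\end{enumerate}

A shift-invariant law is \emph{ergodic} if every event that is invariant, modulo null sets, under all time shifts has probability $0$ or $1$. Call a family of processes \emph{admissible} if its joint law is shift-invariant and ergodic, and each member is a local martingale for the filtration generated by the family.

A family is admissible exactly when all its finite subfamilies are. For the martingale condition, this is (M1). For ergodicity, note that the conditional expectations of a bounded invariant function with respect to finite subfamilies are invariant and approximate that function in $L^2$.

A \emph{martingale law} on a field $K\supseteq\C$ is a probability measure on the product $\sigma$-algebra of $\cC^K$ whose coordinate processes $(X^a)_{a\in K}$ are admissible and satisfy
\[
X^{a+b}=X^a+X^b,\qquad X^{ab}=X^aX^b,\qquad X^\lambda=\lambda
\]
almost surely, for each $a,b\in K$ and $\lambda\in\C$. If $a\ne0$, then $X^aX^{1/a}=1$, so $X^a$ is zero-free. Consequently, $\|a\|:=\|X^a\|$ makes $K$ a metrizable CIA. Extending a martingale law to a larger field does not change this $F$-norm on $K$.

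\subsection{The zero--one law}

\begin{lemma}[Zero or zero-free]\label{lem:dichotomy}
Let $X$ be a process with shift-invariant ergodic law, and suppose that $X$ and $X^2$ are local martingales. Then either $X=0$ or $X$ is zero-free.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<r$, put $\Gamma:=\{\varepsilon<|X_0|<r\}$, and let $\tau$ be the first time $t\ge0$ at which $|X_t|\notin(\varepsilon,r)$. By (M3), the process $1_\Gamma\log(r/|X_{t\wedge\tau}|)$ is a bounded nonnegative martingale. Hence
\[
\mathbb P\bigl(\Gamma,\ \tau<\infty,\ |X_\tau|=\varepsilon\bigr)
\le\mathbb E\left[1_\Gamma\frac{\log(r/|X_0|)}{\log(r/\varepsilon)}\right].
\]
The right side tends to $0$ with $\varepsilon$, by bounded convergence. Letting $r$ run through the integers, we conclude that almost no path with $X_0\ne0$ reaches $0$ at a positive time.

Put $\Gamma_t:=\{X_t\ne0\}$. By shift invariance, for each $t\in\R$, almost every path in $\Gamma_t$ has no zero on $[t,\infty)$. Thus $\Gamma_t\subseteq\Gamma_u$ modulo null sets whenever $t<u$. These events have equal probability, so they agree modulo null sets. By ergodicity, $\Gamma_0$ has probability $0$ or $1$.

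In the first case, $X$ vanishes at all rational times, hence everywhere. In the second, $X$ almost surely has no zero on $[-n,\infty)$ for any integer $n$.
\end{proof}

\subsection{Rational function fields}

\begin{proposition}[Brownian starting point]\label{prop:start}
For every set $J$, the rational function field $\C(z_j:j\in J)$ carries a martingale law.
\end{proposition}

\begin{proof}
Let $\wp$ be the Weierstrass function of the lattice $\Lambda:=\Z+i\Z$. Take independent two-sided planar Brownian motions $B^j$, with $B^j_0$ uniformly distributed in the unit square. Modulo $\Lambda$, every finite subfamily is a stationary Brownian motion on a torus, which is mixing and therefore ergodic. Points are polar for planar Brownian motion, so $B^j$ almost surely avoids $\Lambda$. Thus $Z^j:=\wp(B^j)$ is a process. Write $Z:=(Z^j)_{j\in J}$.

The $B^j$ satisfy the hypothesis of (M3). If $q$ is a nonzero polynomial, then $q(Z)$ and $q(Z)^2$ are therefore local martingales. Moreover, $q(Z_0)\ne0$ almost surely, because a nonzero meromorphic function vanishes only on a null set. By Lemma~\ref{lem:dichotomy}, $q(Z)$ is zero-free.

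Hence $f(Z)$ is a process for every rational function $f$, and it is a local martingale by (M3). The joint law of these processes is the required martingale law.
\end{proof}

\subsection{Completion}

For martingale laws, the ordinary completion already works.

\begin{proposition}[Completion remains a field]\label{prop:completion}
If a field $K$ carries a martingale law, then $\widehat K$ is a field, and the law extends to a martingale law on $\widehat K$ inducing its topology.
\end{proposition}

\begin{proof}
Identify $\widehat K$ with the closure of $\{X^a:a\in K\}$ in the algebra of processes on $\cC^K$. Every $X\in\widehat K$ is the almost sure limit of a sequence $X^{a_k}$. Defining $X$ to be zero where this limit does not exist, we see that $X$ is a shift-equivariant measurable function of the coordinates. Hence the joint law of the family $\widehat K$ is shift-invariant and ergodic. By (M1) and (M2), this family is admissible.

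Let $X\ne0$. Since $X^2\in\widehat K$, Lemma~\ref{lem:dichotomy} shows that $X$ is zero-free. Also $a_k\ne0$ for large $k$, and
\[
X^{1/a_k}=1/X^{a_k}\longrightarrow1/X.
\]
Thus $1/X\in\widehat K$. The joint law of $\widehat K$ is the required extension.
\end{proof}

\section{Algebraic extensions}

A root of a polynomial can be continued along the paths of its coefficients. Choosing the root at random preserves shift invariance, and passing to an ergodic component restores admissibility.

\subsection{Adjoining one root}

\begin{proposition}[Simple extensions]\label{prop:root}
Every martingale law $P$ on $K$ extends to every simple algebraic extension $K(\alpha)$.
\end{proposition}

\begin{proof}
Let $T^d+a_1T^{d-1}+\cdots+a_d$ be the minimal polynomial of $\alpha$. Its discriminant is a nonzero element of $K$, so the associated process is zero-free. Hence
\[
V:=(X^{a_1},\ldots,X^{a_d})
\]
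almost surely stays in the open set $O\subseteq\C^d$ of coefficient vectors of monic polynomials with simple roots. The roots form a $d$-sheeted holomorphic covering of $O$. Thus exactly $d$ continuous root paths lie over almost every path of $V$.

Let $\nu$ be uniformly distributed on $\{1,\ldots,d\}$ and independent of all $X^a$. Let $Y$ be the root path for which $Y_0$ is the $\nu$th root in lexicographic order. For $b=\sum_{k<d}c_k\alpha^k$ with $c_k\in K$, set
\[
X^b:=\sum_{k<d}X^{c_k}Y^k.
\]
This defines an algebra homomorphism on $K(\alpha)$. The filtration $(\cG_t)_{t\ge0}$ generated by these processes is the original one enlarged by $\nu$. By independence, each $X^a$ with $a\in K$ remains a local martingale.

To see that $X^b$ is a local martingale, cover $O$ by open balls $Q_1,Q_2,\ldots$ whose closed concentric doubles lie in $O$. Set $\sigma_0:=0$. If $\sigma_n<\infty$, let $k$ be the least index with $V_{\sigma_n}\in Q_k$, and let $\sigma_{n+1}$ be the next exit time of $V$ from the open double of $Q_k$. On a bounded time interval, $V$ is uniformly continuous and only finitely many indices $k$ occur. Hence $\sigma_n\to\infty$.

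On $[\sigma_n,\sigma_{n+1}]$ we have $Y=h(V)$, where $h$ is one of countably many holomorphic root branches and its choice is $\cG_{\sigma_n}$-measurable. By (M3), each process
\[
X^b_{t\wedge\sigma_{n+1}}-X^b_{t\wedge\sigma_n}
\]
is a local martingale. Summing these and letting $n\to\infty$ shows that $X^b$ is one.

It remains to arrange shift invariance and ergodicity. The joint law $P'$ of $((X^a)_{a\in K},Y)$ is given by
\[
P'(\Gamma)=\frac1d\int N_\Gamma\,dP,
\qquad
N_\Gamma(\omega):=\#\{\text{root paths }y\text{ over }\omega:(\omega,y)\in\Gamma\}.
\]
A shift maps the root paths over $\omega$ bijectively onto those over the shifted path. Thus $P'$ is shift-invariant. If $\Gamma$ is invariant modulo null sets, then so is $N_\Gamma$, which is therefore an almost surely constant integer. Consequently, we may choose an invariant event $\Gamma$ of least positive probability. The conditional law $P'(\,\cdot\mid\Gamma)$ is shift-invariant and ergodic. Its marginal on $\cC^K$ is $P$, since $N_\Gamma$ is constant.

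Finally, $\Gamma$ can be approximated in probability by events in $\bigcup_t\cG_t$. Shifting these events back in time and using invariance of $\Gamma$, we approximate it by events in $\cG_0$. Hence $\Gamma\in\cG_0$ modulo null sets, and conditioning on $\Gamma$ preserves local martingales. The joint law of the $X^b$ under $P'(\,\cdot\mid\Gamma)$ is the required extension.
\end{proof}

\subsection{An algebraically closed complete field}

\begin{lemma}[Unions and algebraic extensions]\label{lem:unions}
Compatible martingale laws on a chain of fields extend to its union. Every martingale law on $K$ extends to every algebraic extension of $K$.
\end{lemma}

\begin{proof}
Since $\cC$ is Polish, Kolmogorov's extension theorem gives a probability measure with the prescribed marginals. All the conditions defining a martingale law can be checked on finite subfamilies. This proves the first assertion. The second follows from it, Proposition~\ref{prop:root}, and Zorn's lemma.
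\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Choose a transcendence basis of $L$ over $\C$. Proposition~\ref{prop:start} and Lemma~\ref{lem:unions} give a martingale law on $K_0:=L$.

Define fields $K_\xi$ with compatible martingale laws for all ordinals $\xi\le\omega_1$. Given $K_\xi$, extend its law to an algebraic closure, and let $K_{\xi+1}$ be the completion of that closure. It is a field with a martingale law by Proposition~\ref{prop:completion}. At limit ordinals, take unions.

The field $K:=K_{\omega_1}$ is a metrizable CIA, and each of its countable subsets lies in some $K_\xi$ with $\xi<\omega_1$. Therefore every nonconstant polynomial over $K$ has a root in some $K_{\xi+1}$, and every Cauchy sequence in $K$ has a limit in some $K_{\xi+1}$. Thus $K$ is algebraically closed and complete. The closure of $L$ is a field by continuity of inversion.
\end{proof}

\section{The separable obstruction}

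The uncountable iteration in the preceding proof reflects a real obstruction. In a separable field, the existence of roots forces their local continuity, and a winding-number argument then produces spectrum.

We use three classical facts. A group with a Polish topology and continuous multiplication has continuous inversion \cite{Montgomery}. A nonmeagre analytic subgroup of a Polish group is open, and a continuous surjective homomorphism of Polish groups is open \cite[Section~1.2]{BK}.

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
The group $K^\times=K\setminus\{0\}$ is Polish. Suppose that the image $H$ of
\[
\psi:K^\times\longrightarrow K^\times,\qquad\psi(x):=x^n,
\]
has countable index. Then $H$ is analytic and nonmeagre, hence open and closed. The map $\psi:K^\times\to H$ is therefore open. Its kernel is finite, so it is a covering map. Choose a continuous section $s$ on a neighbourhood $N\subseteq H$ of $1$.

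Fix $a\in K\setminus\C$, and choose $r>0$ so large that $1-a/\lambda\in N$ whenever $|\lambda|=r$. The map $f(\lambda):=\lambda-a$ is continuous from $\C$ to $K^\times$. Since $\C^\times\subseteq H$, we have $f(r)=r(1-a/r)\in H$. Connectedness gives $f(\C)\subseteq H$. As $\C$ is simply connected, $f$ has a continuous lift $g:\C\to K^\times$ with $g^n=f$.

On the circle $|\lambda|=r$, the continuous function
\[
h(\lambda):=\frac{g(\lambda)}{s(1-a/\lambda)}
\]
satisfies $h(\lambda)^n=\lambda$. All $n$th roots of $\lambda$ in the field $K$ lie in $\C$, and the one-dimensional subspace $\C\subseteq K$ has its usual topology. Thus $h$ is a continuous complex $n$th root of the identity function on a circle about $0$. This is impossible.
\end{proof}

\section{Consequences and the exact failure mechanism}

\subsection{The Gelfand--Mazur problem}

\begin{corollary}[Negative answer for $F$-algebras]
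\leavevmode
\begin{enumerate}
\item There is an infinite-dimensional separable $F$-algebra that is a field. It is a commutative CIA with no characters, in which every nonscalar element has empty spectrum.
\item There is a separable $F$-algebra that is a division algebra and contains elements $p,q$ with $pq-qp=1$.
\item There are connected, locally connected Polish division rings, both commutative and noncommutative, other than $\R$, $\C$ and the quaternions.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\C(z)$ and to the Weyl skew field. A topological algebra with a dense commutative subalgebra is commutative, and every topological vector space is connected and locally connected.
\end{proof}

Part (iii) shows that local compactness cannot be weakened to complete metrizability and separability in Pontryagin's classification of connected division rings. An explicit field as in (i) is also provided by Section~4: it is the closure, under \eqref{eq:ucp}, of the rational functions of the single process $\wp(B)$.

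\subsection{Where the classical proof breaks}

Let $E\ne\C$ be any division algebra that is a CIA, and let $a\in E\setminus\C$. The resolvent $(\lambda-a)^{-1}$ is complex differentiable on all of $\C$ and tends to $0$ at infinity. For $b\in E$ and a continuous linear functional $\varphi$, Liouville's theorem gives $\varphi(b(\lambda-a)^{-1})=0$. Hence
\[
\varphi(b)=\lim_{\lambda\to\infty}\lambda\,\varphi\bigl(b(\lambda-a)^{-1}\bigr)=0.
\]
This is the argument of \cite{Arens}, and it shows that all our examples other than $\C$ have zero continuous dual. The only missing ingredient of the classical proof is a nonzero functional. Our theorems show that completeness and metrizability cannot replace it.

\subsection{What survives}

The complete fields of Sections~4 and~5 retain an entire functional calculus, and their unit groups have a one-parameter subgroup in every direction.

\begin{proposition}[Entire functions operate]
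Let $K$ be complete for a martingale law. For every entire function $f(z)=\sum_kc_kz^k$, the series $f(a)=\sum_kc_ka^k$ converges for all $a\in K$ and depends continuously on $a$. The map $\exp:K\to K^\times$ is a continuous homomorphism with kernel $2\pi i\Z$, and
\[
\lim_{\lambda\to0}\lambda^{-1}\bigl(\exp(\lambda a)-1\bigr)=a.
\]
\end{proposition}

\begin{proof}
Along each path, the partial sums converge locally uniformly to $f(X^a)$. Thus $f(a)$ exists and $X^{f(a)}=f(X^a)$. Continuity, the homomorphism property and the limit formula now follow from their pathwise versions. If $\exp(a)=1$, then $X^a_0=2\pi ik$ with positive probability for some $k\in\Z$. Hence $X^{a-2\pi ik}$ is not zero-free, and $a=2\pi ik$.
\end{proof}

\begin{remark}[Return to the completion problem]
The algebra of \cite{Han} is metrizable and locally convex, and it has countable dimension whenever its nil input does. In that case, Theorem~\ref{thm:rapid} places a Fr\'echet CIA between it and its completion, without changing the spectrum of any original element. For such algebras, the loss of openness can always be avoided by adjoining only rapidly approximable limits.

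We do not know whether the countability assumption in Theorem~\ref{thm:main} can be dropped, at the cost of separability, for noncommutative division algebras. Theorem~\ref{thm:fields} shows that it can be dropped for fields.
\end{remark}

\end{document}
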